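\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\e}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\jv}{\langle v\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
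\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Failure of the quasineutral limit for Penrose stable data]{Failure of the quasineutral limit for the Vlasov-Poisson system with smooth Penrose stable data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q83, 82D10, 35B35, 35B25}

\begin{abstract}
We prove that Penrose stability of the initial datum does not imply the quasineutral limit for electrons. In every dimension, and for every $T>0$, there is a smooth stable datum, arbitrarily close to the Maxwellian and independent of the Debye length $\e$, whose solutions have no limit in Wasserstein distance uniformly on $[0,T]$. For another such datum, the densities are unbounded in every Sobolev space of positive order, on every time interval. In dimension $d\ge2$, perturbations of size $O(\e^\infty)$ of a local Maxwellian with a stratified temperature produce a deviation of order one at any prescribed small time.
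\end{abstract}

\maketitle

\section{Introduction}

\subsection{General overview}
Stability estimates in Wasserstein distances for Vlasov equations start with Dobrushin \cite{Dob} for smooth forces and with Loeper \cite{Loep} for the Coulomb force. Iacobelli \cite{Iac} improved Loeper's estimate by means of kinetic Wasserstein distances, and Iacobelli and Junn\'e \cite{IJ} extended both estimates to all orders $1<p<\infty$. A main purpose of these estimates is the quasineutral limit, in which the Debye length $\e$ tends to zero; see \cite{IacSurvey} for a survey.

Grenier \cite{Gre96} justified this limit for data that are analytic in space. Wasserstein estimates allow one to add a rough perturbation, provided that it is double exponentially small \cite{HKI} or, with the kinetic distance, exponentially small \cite{Iac} in a power of $1/\e$. Some restriction of this kind is needed. Han-Kwan and Hauray \cite{HKH} showed that the limit fails for $\e$-dependent data polynomially close to a Penrose \emph{unstable} equilibrium, and the limit system is ill-posed near such equilibria \cite{HKN,Bar}.

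It is natural to expect that a stability condition on the datum can replace analyticity. This is true for cold electrons \cite{Bre} and near symmetric monotone equilibria \cite{HKH}. For ions, with a linearized Boltzmann law, Han-Kwan and Rousset \cite{HKR} proved it in general: Penrose stable data in a Sobolev space give uniform estimates and convergence, on a time interval independent of $\e$. For electrons in one dimension, the recent preprint \cite{QN26} obtains a short-time limit in Sobolev regularity by an energy method.

We show here that the analogue of the theorem of Han-Kwan and Rousset is false for electrons, in every dimension. In particular, any positive result has to ask more of the datum than smoothness and Penrose stability. To our knowledge, these are the first counterexamples to the quasineutral limit with stable data, and the first with a datum that does not depend on $\e$.

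The cause is that electrons carry long Langmuir waves whose damping is arbitrarily weak, so that stability is not an open condition. Fast particles arriving from a hot region create a bump on the tail of the distribution at once, and the waves then grow at a rate of order $1/\e$. This time-of-flight effect is known in plasma physics \cite{RS}. To turn it into a theorem, one must keep control of the solution while it crosses a time interval of order one on which it is already unstable. We do so with perturbations that generate exactly no field before a prescribed time.

\subsection{Definitions and main results}
Let $\T^d=\R^d/\Z^d$. We consider the Vlasov-Poisson system
\begin{equation}\label{eq:VP}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=-\nabla\phi,\qquad \e^2\dv E=\rho_f-1
\end{equation}
on $\T^d\times\R^d$, where $\rho_f:=\int f\,dv$ and $J_f:=\int vf\,dv$. Its formal limit is the kinetic incompressible Euler system
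\begin{equation}\label{eq:KIE}
\partial_tg+v\cdot\nabla_xg+E\cdot\nabla_vg=0,\qquad E=-\nabla\phi,\qquad \rho_g=1.
\end{equation}
We write $W_p$ for the Wasserstein distance of order $p$ on $\T^d\times\R^d$. Lower bounds are stated for $W_1$, and thus hold for every $W_p$. With $\jv:=(1+|v|^2)^{1/2}$, we set
\[
\|h\|_m^2:=\sum_{|\alpha|\le m}\|\jv^m\partial^\alpha h\|_{L^2}^2,\qquad
[h]_m:=\max_{|\alpha|\le m}\,\sup\, e^{|v|^{1/2}}|\partial^\alpha h|.
\]
The norms $\|\cdot\|_m$ define the Schwartz space $\cS$, and all solutions are real and belong to $C([0,T];\cS)$. For fixed $\e$, the system \eqref{eq:VP} is locally well-posed in this class and conserves $\int|v|^2f+\e^2\|E\|_{L^2}^2$. Moreover, if a solution exists on $[0,T]$, then so do the solutions with nearby data, and they depend continuously on the data.

\begin{definition}\label{def:stable}
A profile $\nu\in\cS(\R^d)$ is \emph{unstable} if
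\[
D_\nu(\lambda,k):=1+\int_{\R^d}\frac{\nu(v)}{(\lambda+ik\cdot v)^2}\,dv
\]
vanishes for some $k\in\R^d$ and $\re\lambda>0$. It is \emph{single-humped} if it is positive and, for each unit vector $\omega$, the marginal $r\mapsto\int_{\omega\cdot v=r}\nu$ has exactly one critical point, which is non-degenerate.

A datum $f^0\in\cS$ is \emph{stable} if $\rho_{f^0}=1$, $\dv J_{f^0}=0$, and $f^0(x,\cdot)$ is single-humped for every $x$.
\end{definition}

A single-humped profile satisfies Penrose's stability criterion \cite{Pen} for all wave vectors and all Debye lengths. The conditions on $\rho_{f^0}$ and $J_{f^0}$ say that the datum is well-prepared, so that the oscillating correctors of \cite{Gre96} vanish. The basic examples are the local Maxwellians
\[
M_\theta(x,v):=(2\pi\theta(x))^{-d/2}e^{-|v|^2/(2\theta(x))},\qquad M:=M_1 .
\]

\medskip
\noindent{\bf (1) Hidden perturbations that become macroscopic.}
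We write $x=(x',x_d)$ and $v=(v',v_d)$.

\begin{definition}\label{def:hidden}
A function $h\in\cS$ is \emph{hidden until} $t_0>0$ if
\[
\int_\R h(x',x_d-tv_d,v',v_d)\,dv_d=0\qquad\text{for all $x$, $v'$ and $0\le t\le t_0$.}
\]
A \emph{reference family} on $[0,\tau]$ is a family $(G_\e,B_\e)_{0<\e\le1}$ of solutions of \eqref{eq:VP} such that $G_\e(0)$ is bounded in $\cS$, and the fields $B_\e$ are independent of $x_d$ and bounded in $C([0,\tau];C^m)$ for every $m$.
\end{definition}

Our main tool says that a reference family can be destabilized at any time at which it has one unstable profile. The size of the deviation does not depend on how small the perturbation is.

\begin{proposition}\label{prop:burst}
Let $g\in\cS$ be such that $g(x_*,\cdot)$ is unstable for some $x_*$. There are $\delta>0$ and a neighborhood $\cV$ of $g$ in $\cS$ with the following property. Let $(G_\e,B_\e)$ be a reference family on $[0,\tau]$ with $G_\e(\tau)\in\cV$ for all small $\e$, and let $N\in\N$. Then, for all small $\e$, there is a function $h$, hidden until $\tau-\sqrt\e$, with
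\[
[h]_N\le\e^N\qquad\text{and}\qquad [h]_m<\infty\ \text{ for all }m,
\]
such that the solution $(f,E)$ of \eqref{eq:VP} with datum $G_\e(0)+h$ exists on $[0,\tau]$. If this datum is non-negative, then
\begin{equation}\label{eq:burst}
\min\Big\{W_1\big(f(\tau),f(\tau-\sqrt\e)\big),\ \|\rho_f(\tau)-1\|_{L^2},\ \e\|E(\tau)\|_{L^2}\Big\}\ge\delta .
\end{equation}
\end{proposition}

\medskip
\noindent{\bf (2) Instability of local Maxwellians.}
The exponential smallness required in \cite{HKI,Iac} cannot be replaced by any power of $\e$, even when all the data are stable.

\begin{theorem}\label{thm:Maxwellian}
Let $d\ge2$, and let $\theta=\theta(x_1)$ be positive, real analytic and non-constant. There is $T_0>0$ such that the solutions of \eqref{eq:VP} with datum $M_\theta$ converge in $C([0,T_0];\cS)$ to a solution $g$ of \eqref{eq:KIE}, and the following holds. For every $\tau\in(0,T_0]$ there are $\delta>0$ and stable data $f^0_\e$ with
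\[
\|f^0_\e-M_\theta\|_m=O(\e^N)\qquad\text{for all $m$ and $N$},
\]
whose solutions $(f_\e,E_\e)$ exist on $[0,\tau]$ and satisfy, for all small $\e$,
\[
\min\Big\{W_1\big(f_\e(\tau),g(\tau)\big),\ \|\rho_{f_\e}(\tau)-1\|_{L^2},\ \e\|E_\e(\tau)\|_{L^2}\Big\}\ge\delta .
\]
\end{theorem}

In particular, $W_p(f^0_\e,M_\theta)=O(\e^N)$ for all finite $p$ and all $N$.

\medskip
\noindent{\bf (3) Failure of the limit for a fixed smooth datum.}
Given $f^0\in\cS$, let $(f_\e,E_\e)$ be the solution of \eqref{eq:VP} with this datum. We say that the quasineutral limit \emph{fails by $\delta$ on $[0,T]$} if there are $\e_j\to0$ and $t_j\in(0,T)$ such that $f_{\e_j}$ exists on $[0,t_j]$ and satisfies \eqref{eq:burst} with $\e=\e_j$ and $\tau=t_j$. By the triangle inequality, this implies that
\[
\liminf_{j\to\infty}\ \sup_{0\le t\le t_j}W_1\big(f_{\e_j}(t),g(t)\big)\ge\delta/2
\]
for \emph{every} $W_1$-continuous curve $g$ on $[0,T]$, whatever equation it solves.

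\begin{theorem}\label{thm:fixed}
Let $T>0$.
\begin{enumerate}[label=\rm(\roman*)]
\item Let $d\ge2$ and let $\theta$ be as in Theorem \ref{thm:Maxwellian}. There is $\delta>0$ such that every neighborhood of $M_\theta$ in $\cS$ contains a stable datum for which the quasineutral limit fails by $\delta$ on $[0,T]$.
\item Let $d\ge1$. Every neighborhood of $M$ in $\cS$ contains a stable datum for which the quasineutral limit fails on $[0,T]$ by some $\delta>0$.
\end{enumerate}
\end{theorem}

Shortening the time interval according to the datum does not restore uniform estimates.

\begin{theorem}\label{thm:instant}
Let $d\ge1$. Every neighborhood of $M$ in $\cS$ contains a stable datum for which there are $\e_j\to0$ and $t_j\to0$ such that $f_{\e_j}$ exists on $[0,t_j]$,
\[
\e_j\|E_{\e_j}(t_j)\|_{L^2}\ge\frac1{|\log\e_j|},\qquad\text{and}\qquad
\|\rho_{f_{\e_j}}(t_j)\|_{H^r}\to\infty\quad\text{for every }r>0 .
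\]
\end{theorem}

\begin{remark}
Our results concern convergence at a fixed time or uniformly in time, as in \cite{Gre96,HKI,Iac,HKH}. We do not follow the solution after the instability saturates, and we do not decide whether a limit exists after averaging in time. The proofs use that the velocity support is unbounded. They do not exclude positive results for classes of data whose stability is propagated by \eqref{eq:KIE}.
\end{remark}

The proof of Proposition \ref{prop:burst} uses Grenier's high order approximation of unstable solutions \cite{Gre00}, which was applied to homogeneous plasmas in \cite{HKH}, and the singular systems of nonlinear geometric optics \cite{JMR}. Hidden perturbations are an exact form of the unmixing behind plasma echoes; see \cite{Bed}.

\section{Macroscopic instability via hidden perturbations}

\subsection{Hidden perturbations}
Let $(G_\e,B_\e)$ be a reference family. We denote by $\cT_\e(t)h$ the solution of the linear Vlasov equation with field $B_\e$ and datum $h$. The characteristic flow changes velocities by a bounded amount, and its derivatives are bounded uniformly in $\e$. Hence $\cT_\e(t)$ and its inverse are uniformly bounded for each of the norms $\|\cdot\|_m$ and $[\,\cdot\,]_m$, and $G_\e$ and $\partial_tG_\e$ are bounded in $\cS$.

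\begin{lemma}\label{lem:hidden}
A function $h$ is hidden until $t_0$ if and only if $\int\cT_\e(t)h\,dv_d=0$ for $0\le t\le t_0$. In that case $\rho_h=0$, $\dv J_h=0$, and $(G_\e+\cT_\e(t)h,B_\e)$ solves \eqref{eq:VP} on $[0,t_0]$.
\end{lemma}

\begin{proof}
The field $B_\e$ is a periodic gradient independent of $x_d$, so its last component is zero. The flow is therefore the product of a flow in $(x',v')$ and of the free flow in $(x_d,v_d)$, which gives the first claim. Then $\cT_\e(t)h$ has zero density on $[0,t_0]$, and the continuity equation gives $\dv J_h=0$.
\end{proof}

With $\widehat\psi(\xi):=\int e^{-i\xi\cdot v}\psi\,dv$, let $\Psi$ be the space of complex functions $\psi(v)$ such that $[\psi]_m<\infty$ for all $m$ and $\widehat\psi$ is supported in $\{\xi_d\ge1\}$. It contains every $\psi$ such that $\widehat\psi$ is of Gevrey class $3/2$ with compact support in this half-space. If $\psi\in\Psi$ and $l\in2\pi\Z^d$ has $l_d\ge0$, then
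\begin{equation}\label{eq:dark}
\int_\R e^{il\cdot x}\,e^{i(t_0-t)l_dv_d}\,\psi(v)\,dv_d=0\qquad\text{for all }t\le t_0 .
\end{equation}
Thus the real and imaginary parts of $\cT_\e(t_0)^{-1}(e^{il\cdot x}\psi)$ are hidden until $t_0$.

\subsection{The two-scale system}
From now on, $g$ and $x_*$ are as in Proposition \ref{prop:burst}, and $\nu:=g(x_*,\cdot)$.

Let $\gamma>0$ be the supremum of $\re\lambda$ over all zeros $(\lambda,k)$ of $D_\nu$ with $\re\lambda>0$. It is finite, since $|D_\nu-1|\le\|\nu\|_{L^1}(\re\lambda)^{-2}$. The set of $k$ for which there is a zero with $\re\lambda>3\gamma/4$ is non-empty, open, and symmetric. We fix such a $k$ with $k_d>0$, and set $\omega:=k/|k|$. We have
\begin{equation}\label{eq:Gamma}
D_\nu(\lambda,k)=1-|k|^{-2}\,\Gamma(i\lambda/|k|),\qquad \Gamma(z):=\int\frac{\nu(v)}{(\omega\cdot v-z)^2}\,dv\quad(\im z>0).
\end{equation}
As $\Gamma$ has countably many critical values, we may change $|k|$ slightly so that the zeros of $D_\nu(\cdot,k)$ are simple. Moreover,
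\begin{equation}\label{eq:Dinfty}
D_\nu(\lambda,nk)=1+O_n(|\lambda|^{-2})\qquad\text{for }\re\lambda\ge\gamma/2,\ n\in\Z,
\end{equation}
because $|\lambda|\le C_n\jv\,|\lambda+ink\cdot v|$ there. So there are finitely many zeros in this half-plane. We fix $\beta\in(2\gamma/3,3\gamma/4)$ that is not the real part of a zero of $D_\nu(\cdot,k)$, and call $\lambda_1,\dots,\lambda_{j_0}$ the zeros with $\re\lambda_j>\beta$. Note that $j_0\ge1$ and $2\beta>\gamma$.

\begin{lemma}\label{lem:dual}
There are $\psi_1,\dots,\psi_{j_0}\in\Psi$ with $\ell_j(\psi_{j'})=\delta_{jj'}$, where
\[
\ell_j(\psi):=-\int\frac{\omega\cdot v}{\lambda_j+ik\cdot v}\,\psi(v)\,dv .
\]
\end{lemma}

\begin{proof}
For $\psi\in\Psi$ we have $\int\psi=0$, so that
\[
\ell_j(\psi)=\frac{\lambda_j}{i|k|}\int_0^\infty e^{-\lambda_js}\,\widehat\psi(sk)\,ds.
\]
Suppose that $\sum b_j\ell_j=0$ on $\Psi$. Concentrating $\widehat\psi\ge0$ near $sk$, we get $\sum b_j\lambda_je^{-\lambda_js}=0$ for all $s>1/k_d$, and hence $b=0$. The forms $\ell_j$ are thus linearly independent on $\Psi$.
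\end{proof}

Given a reference family and $N$, we drop the index $\e$ from $(G,B)$ and set
\begin{equation}\label{eq:L}
L:=\frac{2N+1}{\beta}\,|\log\e|,\qquad t=\tau+\e s,\quad -L\le s\le0,\qquad G_*:=G(\tau).
\end{equation}
Choose $k_\e\in2\pi\e\Z^d$ with $|k_\e-k|\le C\e$. We look for a solution of the form
\begin{equation}\label{eq:ansatz}
f=G+H(s,x,y,v),\qquad E=B+\e^{-1}\cE(s,x,y),\qquad\text{evaluated at } y=k_\e\cdot x/\e,
\end{equation}
where $H$ and $\cE$ are $2\pi$-periodic in $y$. The coefficient of $e^{iny}$ will be called the harmonic $n$. Let $\nabla_\e:=k_\e\partial_y+\e\nabla_x$. Let $\Q_\e$ act on the mode $e^{i(l\cdot x+ny)}$ as the orthogonal projection onto $nk_\e+\e l$, and as zero if this vector vanishes. For $U=(H,\cE)$, we consider the system
\begin{equation}\label{eq:two}
\partial_sU+\cL_\e U+\cN(U,U)=0,
\end{equation}
where
\[
\cL_\e U:=\big(v\cdot\nabla_\e H+\e B\cdot\nabla_vH+\cE\cdot\nabla_vG,\ \Q_\e J_H\big),\qquad
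\cN(U,U'):=(\cE\cdot\nabla_vH',0).
\]
The second equation is Amp\`ere's law. It propagates the constraints
\begin{equation}\label{eq:Gauss}
\cE=\Q_\e\cE,\qquad\nabla_\e\cdot\cE=\rho_H .
\end{equation}
Hence, if $U$ solves \eqref{eq:two} and $\cE=0$, $\rho_H=0$ at $s=-L$, then \eqref{eq:ansatz} solves \eqref{eq:VP}.

We include $y$-derivatives in $\|H\|_m$, use the normalized measure in $y$, and put $\|U\|_m^2:=\|H\|_m^2+\|\cE\|_{H^m}^2$. Let $m_0:=2d+5$. For $m\ge m_0$,
\begin{equation}\label{eq:N}
\|\cN(U,U')\|_m\le C_m\|U\|_m\|U'\|_{m+1}.
\end{equation}

\begin{lemma}\label{lem:energy}
There is $C_0$, depending only on $g$ and $k$, with the following property. Assume that $\|G-g\|_{m_0+1}\le2$, $\e\|B\|_{C^{m_0}}\le1$ and $|k_\e-k|\le1$. Let $U$ solve \eqref{eq:two}, and let $U^{\rm app}$ solve it with right-hand side $R$. As long as $\|U^{\rm app}\|_{m_0+1}\le1$ and $\|U-U^{\rm app}\|_{m_0}\le1$,
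\[
\frac{d}{ds}\|U-U^{\rm app}\|_{m_0}\le C_0\|U-U^{\rm app}\|_{m_0}+\|R\|_{m_0}.
\]
\end{lemma}

\begin{proof}
Write $U-U^{\rm app}=(H,\cE)$ and $R=(R_1,R_2)$. Then $\partial_s\cE=-\Q_\e J_H-R_2$ and
\[
\partial_sH+v\cdot\nabla_\e H+(\e B+\cE^{\rm app}+\cE)\cdot\nabla_vH=-\cE\cdot\nabla_v(G+H^{\rm app})-R_1 .
\]
The transport field is divergence free. Its commutators with $\jv^{m_0}\partial^\alpha$, $|\alpha|\le m_0$, are bounded by $C\|H\|_{m_0}$, by the Sobolev embedding in $(x,y)$. The right-hand side is estimated by \eqref{eq:N}. Finally, $\Q_\e$ has norm at most one on $H^{m_0}$, and $\|J_H\|_{H^{m_0}}\le C\|H\|_{m_0}$.
\end{proof}

As usual, a solution of \eqref{eq:two} with Schwartz datum exists and stays in the Schwartz class as long as $\|U\|_{m_0}$ is bounded. We fix an integer $P\ge2$ with $P\beta\ge C_0$.

\subsection{The frozen problem}
Let $\Q_0$ act as $\omega\otimes\omega$ on the non-zero harmonics, and as $\Q:=\nabla\Delta^{-1}\dv$ on the harmonic $0$. The leading part of $\cL_\e$ is
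\[
\cL_0U:=\big(k\cdot v\,\partial_yH+\cE\cdot\nabla_vG_*,\ \Q_0J_H\big).
\]
Let $\cO\subset\T^d$ be a ball centered at $x_*$. We say that a real function $U$ has \emph{order} $p$ if
\begin{itemize}
\item it has only the harmonics $n=\pm1$ when $p=1$, and $|n|\le p$ when $p\ge2$;
\item its non-zero harmonics vanish for $x\notin\cO$.
\end{itemize}
If $U$ and $U'$ have orders $p$ and $p'$, then $\cN(U,U')$ has order $p+p'$. We measure functions of order $p$ by
\[
\|U\|_{m,p}:=\sup_{-L\le s\le0}e^{-p\beta s}\|U(s)\|_m .
\]
A \emph{seed} is a pair $\big(2\re\sum_jA_j(x)\psi_j(v)e^{iy},\,0\big)$.

\begin{lemma}\label{lem:frozen}
There is $\eta>0$, depending only on $\nu,k,\beta,P$, such that the following holds for small $\e$ whenever
\begin{equation}\label{eq:close}
\sup_{x\in\cO}\|\jv\nabla_v(G_*(x,\cdot)-\nu)\|_{L^1}\le\eta .
\end{equation}
\begin{enumerate}[label=\rm(\roman*)]
\item For $1\le p\le P$, there is a linear operator $\cG$ on functions of order $p$ such that $(\partial_s+\cL_0)\cG S=S$ and $\|\cG S\|_{m,p}\le C\|S\|_{m,p}$. The value of $\cG S$ at $s=-L$ is a seed if $p=1$, and zero if $p\ge2$.
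\item There is $V$ of order one such that $(\partial_s+\cL_0)V=0$, $V(-L)$ is a seed, and $\|V\|_{m,1}\le C$. The harmonic $1$ of $\omega\cdot\cE_V(0)$ has $L^2$-norm at least $c>0$.
\end{enumerate}
Here $m\ge m_0$ is arbitrary, and the smallness of $\e$ may depend on $m$ and on the reference family. The constant $c$ depends only on $\cO$, and $C$ depends only on $\nu,k,\beta,P,\cO,m$ and a bound for $\|G_*\|_{m+d+2}$.
\end{lemma}

\begin{proof}
We treat each harmonic $n\ge0$ separately and define the others by conjugation. Let $S=(S_1,S_2)$, and let $|U|$ be the $L^2_x$-norm of $\|\jv H\|_{L^1_v}+|\cE|$. We normalize $S$ so that $|S(s)|\le e^{p\beta s}$.

\emph{Step 1: $n\ge1$, with $G_*$ replaced by $\nu$.} The component of $\cE$ orthogonal to $\omega$ is a primitive of the same component of $S_2$. It is $O(e^{p\beta s})$, and we move its contribution into $S_1$. Let $e_\omega:=\omega\cdot\cE$, with $e_\omega(-L)=0$. Integrating the equation for $H$, we find
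\[
\partial_se_\omega+\int_{-L}^sK(s-s')e_\omega(s')\,ds'=\sigma+\sigma_0,\qquad K(s):=-\int(\omega\cdot v)(\omega\cdot\nabla\nu)e^{-isnk\cdot v}\,dv .
\]
Here $\sigma=O(e^{p\beta s})$ comes from $S$, all bounds being in $L^2_x$, and
\[
\sigma_0(s):=-\int\omega\cdot v\ e^{-i(s+L)nk\cdot v}H(-L)\,dv .
\]
An integration by parts shows that the Laplace transform of $K$ is $\lambda(D_\nu(\lambda,nk)-1)$. Therefore
\[
e_\omega(s)=\int_{-L}^sr(s-s')(\sigma+\sigma_0)(s')\,ds',
\]
where $r$ has Laplace transform $1/(\lambda D_\nu(\lambda,nk))$. By \eqref{eq:Dinfty}, this is $1/\lambda+O(|\lambda|^{-3})$ at infinity, so we can shift the contour in the inversion formula.

If $p\ge2$, we get $|r(s)|\le Ce^{b s}$ with $\gamma<b<2\beta$. Taking $H(-L)=0$ gives $e_\omega=O(e^{p\beta s})$.

If $p=n=1$, we get
\[
r(s)=\sum_jc_je^{\lambda_js}+O(e^{bs}),\qquad b<\beta,\quad c_j\ne0.
\]
We extend $\sigma$ by zero for $s>0$, and take
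\[
H(-L)=\sum_jA_j\psi_j,\qquad A_j:=-e^{-\lambda_jL}\int_{-L}^0e^{-\lambda_js}\sigma(s)\,ds=O(e^{-\beta L}).
\]
Then $\sigma+\sigma_0=O(e^{\beta s})$ on $[-L,\infty)$. By Lemma \ref{lem:dual},
\[
\int_{-L}^\infty e^{-\lambda_js}\sigma_0\,ds=e^{\lambda_jL}A_j,\qquad\text{so that}\qquad\int_{-L}^\infty e^{-\lambda_js}(\sigma+\sigma_0)\,ds=0.
\]
The contribution of $\lambda_j$ to $e_\omega$ is therefore $-c_j\int_s^\infty e^{\lambda_j(s-s')}(\sigma+\sigma_0)\,ds'=O(e^{\beta s})$, and $e_\omega=O(e^{\beta s})$.

In both cases the equation for $H$ then gives $|U(s)|\le Ce^{p\beta s}$, with $C$ independent of $L$. The solution operator acts pointwise in $x$ and commutes with $\nabla_x$.

\emph{Step 2: $n\ge1$, in general.} We treat $\cE\cdot\nabla_v(G_*-\nu)$ as a source. By \eqref{eq:close}, it has norm at most $\eta|U|$, so a Neumann series defines $\cG$ when $\eta$ is small. Differentiating the equation in $x$ and arguing by induction on the number of derivatives, we bound $e^{-p\beta s}\cE$ and $e^{\beta L}A_j$ in $H^m_x$ by $C\|S\|_{m,p}$. We then recover $H$ from Duhamel's formula. Derivatives in $v$ produce powers of $s-s'$, which are absorbed by the exponential weight.

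\emph{Step 3: $n=0$.} We take zero data at $s=-L$. The current satisfies
\[
\partial_sJ_H=\rho_{G_*}\cE+\int vS_1\,dv,\qquad\partial_s\cE=-\Q J_H+S_2,\qquad\rho_{G_*}=1+\e^2\dv B(\tau).
\]
When $\rho_{G_*}$ is replaced by $1$, the group generated by this system grows at most linearly in $H^m_x$. The term $\e^2\dv B(\tau)\,\cE$ is absorbed for small $\e$. This bounds $\cE$, hence $H$, and proves (i).

\emph{Step 4: proof of {\rm(ii)}.} Let $U_*$ be the solution of the problem of Step 1 with $n=1$, $S=0$ and $H(-L)=c_1^{-1}e^{-\lambda_1L}\psi_1$. The same computation gives
\[
e_\omega(s)=e^{\lambda_1s}+O\big(e^{-(\re\lambda_1-\beta)L}e^{\beta s}\big).
\]
Fix a non-zero real $\chi\in C^\infty_c(\cO)$, and set $V_*:=2\re(\chi U_*e^{iy})$ and $V:=V_*-\cG(\partial_s+\cL_0)V_*$. Since $(\partial_s+\cL_0)V_*=(\cE_{V_*}\cdot\nabla_v(G_*-\nu),0)$, Steps 1 and 2 give $|V(0)-V_*(0)|\le C\eta\|\chi\|_{L^2}$ for the harmonic $1$, with $C$ independent of $\cO$. We decrease $\eta$ so that $c=\|\chi\|_{L^2}/2$ works.
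\end{proof}

\subsection{Proof of the instability estimate}

\begin{proof}[Proof of Proposition \ref{prop:burst}]
Choose $\cO$ so that \eqref{eq:close} holds for $g$ with $\eta/2$ in place of $\eta$. Let $m_1:=m_0+P+d+2$. Let $\cV$ be a ball for $\|\cdot\|_{m_1}$, centered at $g$ and of radius at most one, on which \eqref{eq:close} holds. In this proof, $C$ and $c$ depend only on $g$. The constants $C'$ may also depend on the reference family, on $N$ and on the order of the norms, but not on $\e$. Since $G-G_*=O(\e L)$ in $\cS$ for $-L\le s\le0$, the hypotheses of Lemma \ref{lem:energy} on $G$, $B$ and $k_\e$ hold for small $\e$.

\emph{Step 1: an approximate inverse.} Fix an integer $q$ such that $\e^qe^{C_0L}\le\e^2$; by \eqref{eq:L}, it depends only on $g$ and $N$. On the harmonics $0<|n|\le P$, we replace the symbol of $\Q_\e$ by its Taylor polynomial of degree $q-1$ in the variable $\e l$. We call $\widetilde\cL_\e$ the resulting operator, and set $\cD:=\widetilde\cL_\e-\cL_0$. On these harmonics $\cD$ is a differential operator in $x$, so it preserves the order. For $U$ of order at most $P$, we have
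\[
\|(\cL_\e-\widetilde\cL_\e)U\|_m\le C'\e^q\|U\|_{m+q},\qquad \|\cD U\|_m\le C'\e^{1/2}\|U\|_{m+q}.
\]
Indeed, each term in $\cD$ contains a power of $\e$ or one of the factors $k_\e-k$ and $G-G_*$. The operator
\[
\cG_\e:=\cG\sum_{j=0}^{2q-1}(-\cD\cG)^j\qquad\text{satisfies}\qquad(\partial_s+\widetilde\cL_\e)\cG_\e=I-(\cD\cG)^{2q}.
\]
Thus $\cG_\e$ is a right inverse of $\partial_s+\cL_\e$ up to $O(\e^q)$, and $\cG_\e=\cG+O(\e^{1/2})$. Both errors are measured with a finite loss of derivatives and weights.

\emph{Step 2: an approximate solution.} For $0<a<1$, define
\[
U_1:=V-\cG_\e\cD V,\qquad U_p:=-\cG_\e\sum_{j=1}^{p-1}\cN(U_j,U_{p-j})\quad(2\le p\le P),\qquad U^{\rm app}:=\sum_{p=1}^Pa^pU_p .
\]
Each $U_p$ has order $p$, and $\|U_p\|_{m,p}\le C'$ for every $m$. For small $\e$, the contributions of $\cG_\e-\cG$ and of $\cD V$ are at most one. Lemma \ref{lem:frozen} and \eqref{eq:N} then give, by induction on $p$,
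\[
\|U_p\|_{m_0+P+1-p,\,p}\le C .
\]
Consequently $\|U^{\rm app}\|_{m_0+1}\le Ca$, and $U^{\rm app}$ solves \eqref{eq:two} with a right-hand side $R$ such that
\begin{equation}\label{eq:R}
\|R(s)\|_{m_0}\le Ca^{P+1}e^{(P+1)\beta s}+C'\e^q .
\end{equation}
Moreover, $U^{\rm app}(-L)$ is a seed whose coefficients satisfy $\|A_j\|_{H^m}\le C'e^{-\beta L}=C'\e^{2N+1}$ for every $m$.

\emph{Step 3: the exact solution.} Let $A_j^\sharp$ be the projection of $A_j$ onto the frequencies $|l|\le k_d/(2\e)$, so that $\|A_j-A_j^\sharp\|_{H^{m_0}}\le C'\e^q$. Let $U=(H,\cE)$ solve \eqref{eq:two}, starting at $s=-L$ from the seed with coefficients $A_j^\sharp$. We have $(P+1)\beta\ge C_0+\beta$. So Lemma \ref{lem:energy} and \eqref{eq:R} give
\[
\|U-U^{\rm app}\|_{m_0}\le Ca^{P+1}+C'(1+L)\e^qe^{C_0L}\le Ca^{P+1}+\e,
\]
as long as the left-hand side is at most one. If $a$ is small, depending only on $g$, then $U$ exists on $[-L,0]$ and
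\begin{equation}\label{eq:final}
\|U\|_{m_0}\le C,\qquad\|U(0)-aV(0)\|_{m_0}\le Ca^2+C'\e^{1/2}.
\end{equation}

Set $t_0:=\tau-\e L\ge\tau-\sqrt\e$ and
\[
h:=\cT_\e(t_0)^{-1}\Big(2\re\sum_jA_j^\sharp(x)\,e^{ik_\e\cdot x/\e}\,\psi_j(v)\Big).
\]
Every frequency of $A_j^\sharp e^{ik_\e\cdot x/\e}$ has a positive last component. By \eqref{eq:dark}, $h$ is hidden until $t_0$. All the norms $[h]_m$ are finite, and $[h]_N\le C'\e^{2N+1}\e^{-N}\le\e^N$. By Lemma \ref{lem:hidden}, the solution with datum $G(0)+h$ equals $(G+\cT_\e(t)h,B)$ on $[0,t_0]$. On $[t_0,\tau]$, it is given by \eqref{eq:ansatz}.

\emph{Step 4: lower bounds.} We now fix $a$ so small that, by \eqref{eq:final} and Lemma \ref{lem:frozen}(ii), the harmonic $1$ of $\omega\cdot\cE(0)$ has norm at least $c$. By \eqref{eq:Gauss}, $\rho_H=k\cdot\partial_y\cE+O(\e)$. Hence both $\cE(0)$ and $\rho_H(0)$ are bounded below by $c$ in $L^2_{x,y}$. For $\Phi$ bounded in $H^{m_0}_{x,y}$, Fourier expansion gives
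\[
\int\Phi(x,k_\e\cdot x/\e)\,dx=\iint\Phi\,dx\,dy+O(\e).
\]
Applying this to $|\cE(0)|^2$ and $\rho_H(0)^2$, we obtain $\e\|E(\tau)\|_{L^2}\ge c$ and $\|\rho_f(\tau)-1\|_{L^2}\ge c$.

At time $\tau-\sqrt\e$ the field is $B$, which is bounded. Conservation of energy therefore gives
\[
\int|v|^2f(\tau-\sqrt\e)-\int|v|^2f(\tau)\ge c .
\]
At both times $\int|v|^3f\le C$, by \eqref{eq:final} and the bounds on $G$ and $h$. Testing against $\min\{|v|^2,b^2\}$, we get
\[
c\le Cb\,W_1\big(f(\tau),f(\tau-\sqrt\e)\big)+C/b\qquad\text{for all }b>0.
\]
Taking $b$ large completes the proof of \eqref{eq:burst}.
\end{proof}

\section{The quasineutral limit revisited for stable data}

\subsection{Instantaneous loss of stability}
We first give a form of Penrose's criterion \cite{Pen} adapted to the tail of a profile.

\begin{lemma}\label{lem:tail}
For each bounded subset of $\cS(\R^d)$, there is $c_0$ with the following property. If $\nu$ belongs to this set, has integral one, and its marginal $F$ in $v_1$ satisfies $F'(c)>0$ for some $c\ge c_0$, then $\nu$ is unstable.
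\end{lemma}

\begin{proof}
Let $\Gamma(z)=\int F'(u)(u-z)^{-1}du$ be the function in \eqref{eq:Gamma} with $\omega=e_1$. We must show that it takes a positive value on $\{\im z>0\}$. If it does not, then it also omits $0$, being an open map. It then has a continuous argument in $(0,2\pi)$. Uniformly on the bounded set and in $\im z>0$,
\[
z^2\Gamma(z)=1+\int\frac{u^2F'(u)}{u-z}\,du=1+O(|z|^{-1}).
\]
Hence, for $c_0$ large, $|\arg\Gamma(ce^{i\varphi})-(2\pi-2\varphi)|\le\pi/6$ for $0<\varphi\le\pi/2$. Indeed, this holds modulo $2\pi$, it holds at $\varphi=\pi/2$, and the argument is continuous. For small $\varphi$ it follows that $\arg\Gamma\in(3\pi/2,2\pi)$, so $\im\Gamma<0$. Letting $\varphi\to0$ gives $\pi F'(c)\le0$, a contradiction.
\end{proof}

We say that a stable datum $g^0$ has \emph{margin} $\eta>0$ if $g^0+h$ is single-humped at every $x$ whenever $[h]_2\le\eta$. If such an $h$ is also hidden, then $g^0+h$ is stable by Lemma \ref{lem:hidden}. Note that the first two derivatives of any marginal of $h$ are bounded by
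\begin{equation}\label{eq:marg}
C[h]_2\,e^{-|r|^{1/2}/2}.
\end{equation}

In dimension one, there is an explicit solution that loses stability at once.

\begin{lemma}\label{lem:explicit}
Let $d=1$, $\psi(v):=e^{-(1+iv)^{1/3}}$ and $\mu:=|\psi|$. For small $\kappa>0$,
\[
g(t,x,v):=\Big(1-\kappa\int\mu\Big)M(v)+\kappa\mu(v)+\frac\kappa4\re\big(e^{2\pi i(x-tv)}\psi(v)\big)
\]
solves \eqref{eq:VP} for all $t\ge0$ and all $\e$, with $E=0$. The datum $g(0)$ is stable and has a positive margin. If $t>0$, $[h]_1<\infty$ and $\rho_h=0$, then $(g(t)+h)(x,\cdot)$ is unstable for every $x$.
\end{lemma}

\begin{proof}
The function $\psi$ is holomorphic and rapidly decaying in $\{\im v<1/2\}$. Hence $\int e^{-2\pi itv}\psi\,dv=0$ for $t\ge0$, so $\rho_g=1$ and $\dv J_g=0$. As $g$ solves the free transport equation, this proves the first claim. We have
\[
\mu\ge e^{-\jv^{1/3}},\qquad\mu'=-\tfrac13\jv^{-2/3}\sin\big(\tfrac23\arctan v\big)\mu,\qquad|\psi'|=\tfrac13\jv^{-2/3}\mu .
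\]
Thus $g(0)\ge\kappa\mu/2$. For $|v|\ge1$, we have $|\psi'|\le2|\mu'|$, so that
\[
-\operatorname{sgn}(v)\,\partial_vg(0)\ge\kappa|\mu'|/2\ge c\kappa\,e^{-|v|^{1/2}}.
\]
On $[-1,1]$, the profile $g(0,x,\cdot)$ is $C^2$-close to $M$. This gives stability and a positive margin. For $t>0$ and $v\to+\infty$,
\[
\partial_v(g+h)=\frac{\kappa\pi t}{2}\im\big(e^{2\pi i(x-tv)}\psi\big)+o(\mu).
\]
The phase of $e^{2\pi i(x-tv)}\psi$ tends to $-\infty$, so this derivative is positive at arbitrarily large $v$. We conclude by Lemma \ref{lem:tail}.
\end{proof}

We turn to local Maxwellians. To leave room for hidden perturbations, we add a small homogeneous tail. Let $\mu_d(v):=c_de^{-\jv^{1/3}}$ have integral one, and set
\[
g^0_\kappa:=(1-\kappa)M_\theta+\kappa\mu_d,\qquad0\le\kappa\le1/2 .
\]
Parts (ii) and (iii) below are a version of Grenier's theorem \cite{Gre96}. We include a proof because we need a bound on the field itself, with unbounded velocities. It uses Grenier's decomposition into fluids and a norm of the type introduced by Chemin \cite{Che}.

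\begin{lemma}\label{lem:Maxwellian}
Let $\theta$ be as in Theorem \ref{thm:Maxwellian}. There are $T_0,c>0$ such that:
\begin{enumerate}[label=\rm(\roman*)]
\item the datum $g^0_\kappa$ is stable, and has margin $c\kappa$ if $\kappa>0$;
\item the solution $(G_{\kappa,\e},B_{\kappa,\e})$ of \eqref{eq:VP} with datum $g^0_\kappa$ exists on $[0,T_0]$, and its field depends only on $(t,x_1)$ and is bounded in $C([0,T_0];C^m)$ for every $m$, uniformly in $\kappa$ and $\e$;
\item as $(\kappa,\e)\to0$, $G_{\kappa,\e}$ converges in $C([0,T_0];\cS)$ to a solution $g$ of \eqref{eq:KIE};
\item the profile $g(t,0,\cdot)$ is unstable for every $0<t\le T_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Proof of {\rm(i)}.} The marginals $F$ of $g^0_\kappa$ are even, and $F''\le-c$ on a fixed interval $[-r_0,r_0]$. For $r\ge r_0$, the contribution of $\mu_d$ gives $-F'(r)\ge c\kappa e^{-2r^{1/3}}$. We conclude by \eqref{eq:marg} and the bound $g^0_\kappa\ge\kappa\mu_d$.

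\emph{Proof of {\rm(ii)}.} We write $x$ for $x_1$, and $F^0(x,u)$ for the marginal of $g^0_\kappa$ in $v_1$. For each $u\in\R$, consider a fluid with density $\varrho_u$ and velocity $u+w_u$. Let $\rho,J,S,Q$ be the moments $\int\varrho_u(u+w_u)^j\,du$ for $j=0,1,2,3$. With a real unknown $\Pi$ and a complex unknown $Z$, we solve
\begin{equation}\label{eq:CK}
\begin{aligned}
(\partial_t+u\partial_x)\varrho_u&=-\partial_x(\varrho_uw_u),&\quad(\partial_t+u\partial_x)w_u&=-w_u\partial_xw_u+E,\\
\partial_t\Pi&=-\partial_xQ+3JE,&(\partial_t+i/\e)Z&=\partial_xQ-3JE,
\end{aligned}
\end{equation}
where $E:=\partial_x(\Pi+\re Z)$. The data are $\varrho_u=F^0(\cdot,u)$, $w_u=0$ and $\Pi=-Z=S(0)$.

For $\sigma>0$ small and $\Lambda$ large, let $T_0:=\sigma/\Lambda$. Let $X$ be the Banach algebra with norm
\[
\|a\|_X:=\sum_l\ \sup_{0\le t\le T_0}e^{(3\sigma-\Lambda t)(1+|l|)}|\widehat a(t,l)| .
\]
Let $I$ be any operator of the form $\widehat{Ib}(t,l)=\int_0^te^{i(t-s)\vartheta(l)}\,\widehat b(s,l)\,ds$, with $\vartheta$ real. Then
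\begin{equation}\label{eq:Duhamel}
\|I(a\,\partial_xb)\|_X+\|I(ab)\|_X\le C_\sigma\Lambda^{-1}\|a\|_X\|b\|_X .
\end{equation}
To see this, use $|l'|e^{-\sigma(|l'|+|l-l'|-|l|)}\le|l|+1/\sigma$ in the convolution sum, and note that the time integral gains a factor $\Lambda^{-1}(1+|l|)^{-1}$.

Since $\theta$ is analytic, $\int\langle u\rangle^3\|F^0(\cdot,u)\|_X\,du$ is bounded for small $\sigma$. Each right-hand side in \eqref{eq:CK} is a sum of terms $a\,\partial_xb$, with $a$ and $b$ polynomial in the unknowns. By \eqref{eq:Duhamel}, for $\Lambda$ large the Duhamel form of \eqref{eq:CK} is a contraction on a ball for the norm
\[
\int\langle u\rangle^3\|\varrho_u\|_X\,du+\sup_u\|w_u\|_X+\|\Pi\|_X+\|Z\|_X .
\]
The ball is independent of $\kappa$, $\e$ and $\Lambda$. In particular, $E$ is bounded in $X$.

We check Poisson's equation. The real and imaginary parts of the equation for $Z$ give $\e^2\partial_t^2E+E=\partial_x\Pi$, with $E=\partial_tE=0$ at $t=0$. The moments satisfy
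\[
\partial_t\rho+\partial_xJ=0,\qquad\partial_tJ+\partial_xS=\rho E,\qquad\partial_tS+\partial_xQ=2JE.
\]
Therefore $r_1:=\rho-1-\e^2\partial_xE$, $r_2:=J+\e^2\partial_tE$ and $r_3:=\Pi-S+\e^2E^2/2$ vanish at $t=0$ and solve
\[
\partial_tr_1=-\partial_xr_2,\qquad\partial_tr_2=\partial_xr_3+Er_1,\qquad\partial_tr_3=Er_2 .
\]
By \eqref{eq:Duhamel}, with $2\sigma$ in place of $3\sigma$ in the norm, they vanish identically if $\Lambda$ is large.

Let $G_{\kappa,\e}$ be the transport of $g^0_\kappa$ by the field $B_{\kappa,\e}:=Ee_1$. Its marginal in $v_1$ equals $\int\varrho_u\,\delta_{u+w_u}\,du$, because both solve the same linear equation with the same datum. Its density is thus $\rho$, which proves (ii).

\emph{Proof of {\rm(iii)}.} Let $(\kappa,\e)\to0$. Then $Z=i\e\,\partial_t(Z+\Pi)$ tends to zero in distributions. Along a subsequence, $\Pi$ converges uniformly and $E$ converges weakly-$*$ to $\bar E=\partial_x\Pi$. For each $u$, the functions $w_u$ and $\varrho_u$ converge to the smooth solutions of their equations with field $\bar E$. The moments converge by dominated convergence. The limit is thus a fixed point, in the same ball, of the contraction obtained by setting $Z=0$ in the first three equations of \eqref{eq:CK}. It is therefore unique. The characteristic flows converge together with their derivatives, and $\rho\to1$. This proves (iii).

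\emph{Proof of {\rm(iv)}.} Let $F(t,\cdot)$ be the marginal in $v_1$ of $g(t,0,\cdot)$, and let $b>0$. The characteristic through $(x_1,v_1)=(0,b/t)$ at time $t$ starts from $\big(-b+O(t^2),\,b/t+O(t)\big)$. Hence
\[
\lim_{t\to0}t^2\log F(t,b/t)=-\frac{b^2}{2\theta(-b)} .
\]
Choose $b_1<b_2<b_1+1$ such that $\theta$ is minimal at $-b_1$ and maximal at $-b_2$. For $b_1$ large, we have $b_2^2/\theta(-b_2)<b_1^2/\theta(-b_1)$. Then $F(t,b_2/t)>F(t,b_1/t)$ for all small $t$, so $F(t,\cdot)$ has a positive slope at some velocity larger than $b_1/t$. The profiles $g(t,0,\cdot)$ are bounded in $\cS(\R^d)$. Lemma \ref{lem:tail} therefore gives (iv), after decreasing $T_0$.
\end{proof}

\subsection{Local Maxwellians}

\begin{proof}[Proof of Theorem \ref{thm:Maxwellian}]
The convergence is Lemma \ref{lem:Maxwellian}(iii) with $\kappa=0$. Let $\tau\in(0,T_0]$, and let $\delta$ and $\cV$ be given by Proposition \ref{prop:burst} for $g(\tau)$. Fix $N\ge2$ and take $\kappa=\e^N/2$. The solutions $G_{\kappa,\e}$ form a reference family, and $G_{\kappa,\e}(\tau)\in\cV$ for small $\e$. We apply the proposition with $N+1$ in place of $N$, and set $f^0_\e:=g^0_\kappa+h$.

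For small $\e$ we have $[h]_2\le\e^{N+1}\le c\kappa$, so $f^0_\e$ is stable, and $\|f^0_\e-M_\theta\|_N\le\e^{N-1}$. By Lemma \ref{lem:hidden}, $f_\e(\tau-\sqrt\e)\to g(\tau)$ in $\cS$. So \eqref{eq:burst} gives the required lower bound with $\delta/2$, for all $\e$ below a threshold depending on $N$. Since $\delta$ does not depend on $N$, we conclude by letting $N=N(\e)$ tend to infinity slowly enough.
\end{proof}

\subsection{Fixed data}
We superpose infinitely many hidden perturbations, each acting at its own Debye length and at an earlier time than the previous one. When a new perturbation acts, the previous ones are still hidden and belong to the reference family.

\begin{lemma}\label{lem:sum}
Let $(G_\e,B_\e)$ be a reference family on $[0,t_1]$ whose datum $g^0$ is independent of $\e$, stable, and has a positive margin. Let $g$, $\delta$, $\cV$ be as in Proposition \ref{prop:burst}, with $\cV$ a ball of radius $b$ for $\|\cdot\|_{m_1}$ centered at $g$. Assume that, for some $0<t_\infty<t_1$ and all small $\e$,
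\[
\|G_\e(t)-g\|_{m_1}<b/2\qquad\text{for }t_\infty\le t\le t_1.
\]
Then every neighborhood of $g^0$ in $\cS$ contains a stable datum for which the quasineutral limit fails by $\delta/2$ on $[0,T]$, for any $T>t_1$.
\end{lemma}

\begin{proof}
Fix a strictly decreasing sequence $t_j\downarrow t_\infty$. Let $m\ge m_1$ and $\eta_0>0$ be such that every $h$ with $[h]_m\le\eta_0$ has the following properties: $g^0+h$ lies in the given neighborhood, $[h]_2$ is at most the margin of $g^0$, and $\|\cT_\e(t)h\|_{m_1}<b/2$ for all $\e$ and $t$. We construct by induction $\e_j\le1/j$, functions $h_j$ hidden until $t_{j+1}$, integers $n_j\ge m+j$, and numbers $\eta_j>0$, such that
\begin{equation}\label{eq:induction}
[h_j]_{n_j}\le2^{-j}\min\{\eta_0,\dots,\eta_{j-1}\}.
\end{equation}

Suppose that this has been done up to rank $j-1$. By Lemma \ref{lem:hidden},
\[
\big(G_\e+\cT_\e(t)(h_1+\dots+h_{j-1}),\,B_\e\big)
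\]
is a reference family on $[0,t_j]$. Its value at $t_j$ lies in $\cV$ for small $\e$. We apply Proposition \ref{prop:burst} with $\tau=t_j$ and $N=n_j$, where $n_1:=m+1$ and $n_j$ for $j\ge2$ was fixed at the previous rank. We choose $\e_j$ so small that \eqref{eq:induction} holds and $t_j-\sqrt{\e_j}\ge t_{j+1}$.

The datum $f^0_j:=g^0+h_1+\dots+h_j$ is stable, and its solution satisfies \eqref{eq:burst} for $(\e,\tau)=(\e_j,t_j)$. By continuous dependence at fixed $\e_j$, there are $n_{j+1}>n_j$ and $\eta_j>0$ with the following property. If $f^0$ is a probability density in $\cS$ with $[f^0-f^0_j]_{n_{j+1}}\le\eta_j$, then its solution for $\e=\e_j$ exists on $[0,t_j]$ and satisfies \eqref{eq:burst} with $\delta/2$. This completes the induction.

By \eqref{eq:induction}, the series $h=\sum h_j$ converges for each norm $[\,\cdot\,]_n$. Its sum is hidden until $t_\infty$, and $[h]_m\le\eta_0$. Hence $f^0:=g^0+h$ is stable and lies in the given neighborhood. Finally, $[f^0-f^0_j]_{n_{j+1}}\le\eta_j$ for every $j$.
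\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
(i) Let $g$ be given by Lemma \ref{lem:Maxwellian}, and fix $0<t_\infty<\min\{T,T_0\}$. We apply Proposition \ref{prop:burst} to $g(t_\infty)$. This gives $\delta$ and $\cV$, which do not depend on $\kappa$. By Lemma \ref{lem:Maxwellian}(iii), if $t_1>t_\infty$ is close to $t_\infty$, then the family $G_{\kappa,\e}$ satisfies the hypotheses of Lemma \ref{lem:sum} for every sufficiently small $\kappa>0$. Since $g^0_\kappa\to M_\theta$ in $\cS$ as $\kappa\to0$, the claim follows.

(ii) For $d=1$, we use the solution $g$ of Lemma \ref{lem:explicit} as the reference family, with $\kappa$ small. We apply Proposition \ref{prop:burst} to $g(t_\infty)$ for some $t_\infty\in(0,T)$, and then Lemma \ref{lem:sum} with $t_1$ close to $t_\infty$.

For $d\ge2$, we multiply the one-dimensional solutions by the standard Gaussian in $(v_2,\dots,v_d)$. This gives solutions of \eqref{eq:VP}, and the quantities in \eqref{eq:burst} do not decrease. It remains to check that the datum is single-humped. Up to a dilation, each marginal is a Gaussian, a one-dimensional single-humped profile $F$, or the convolution of such an $F$ with a Gaussian of variance $\varsigma>0$. In the last case, let $c$ be the critical point of $F$. Up to a positive factor, the derivative of the convolution at $r$ is
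\[
\int F'(u)\,e^{-u^2/(2\varsigma)}\,e^{r(u-c)/\varsigma}\,du .
\]
This function of $r$ has a negative derivative, because $(u-c)F'(u)<0$ for $u\ne c$. The convolution therefore has exactly one critical point, which is non-degenerate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:instant}]
As above, it suffices to treat $d=1$. We repeat the induction of Lemma \ref{lem:sum} with $t_j=2^{-j}$, starting from the solution $g$ of Lemma \ref{lem:explicit}. At rank $j$, the reference family is $g$ plus the free transport of $h_1+\dots+h_{j-1}$. It does not depend on $\e$, and by Lemma \ref{lem:explicit} its profiles at time $t_j$ are unstable. We apply Proposition \ref{prop:burst} to its value at $t_j$, which gives a constant $\delta_j>0$. We then choose $\e_j$ so small that, in addition, $\delta_j/2\ge1/|\log\e_j|$.

The resulting datum is stable and arbitrarily close to $M$. Its solutions satisfy \eqref{eq:burst} at $(\e_j,t_j)$ with $1/|\log\e_j|$ in place of $\delta$. Let $u_j:=\rho_{f_{\e_j}}(t_j)-1$. By conservation of energy,
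\[
\|u_j\|_{H^{-1}}\le C\e_j^2\|E_{\e_j}(t_j)\|_{L^2}\le C\e_j.
\]
Interpolating $L^2$ between $H^{-1}$ and $H^r$, we conclude that
\[
\|u_j\|_{H^r}\ge\|u_j\|_{L^2}^{1+r}\,\|u_j\|_{H^{-1}}^{-r}\ge c\,\e_j^{-r}\,|\log\e_j|^{-1-r}\to\infty .\qedhere
\]
\end{proof}

\end{document}
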